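\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\fM}{\mathfrak M}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\oh}{\mathcal O}
\newcommand{\hX}{\widehat X}
\newcommand{\Kum}{\mathrm{Kum}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
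\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[From one Lagrangian to a covering family]{From one Lagrangian subvariety to a Lagrangian covering family of a hyperk\"ahler variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
O'Grady conjectured that every projective hyperk\"ahler variety is covered by Lagrangian subvarieties. We prove that the conjecture holds for a locally complete polarized family of generalized Kummer type as soon as its very general member contains one Lagrangian subvariety. For $\mathrm{K3}^{[n]}$-type, one Lagrangian subvariety that moves is enough. Without any hypothesis, we show that if $X$ is projective of generalized Kummer type, then $X\times X$ is covered by Lagrangians, and that $X$ is covered by isotropic subvarieties of dimension at least $\frac14\dim X$ when $\dim X\geq 8$. As an application, the Bridgeland moduli spaces with primitive class attached to a very general cubic fourfold satisfy the conjecture in all dimensions.
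\end{abstract}

\maketitle

\section{Introduction}

\subsection{Moduli spaces of sheaves and hyperk\"ahler varieties}
Two infinite series of deformation types of hyperk\"ahler manifolds are known. The \emph{$\mathrm{K3}^{[n]}$-type} contains the moduli spaces of stable sheaves on K3 surfaces with primitive Mukai vector $v$ of square $2n-2$. The generalized Kummer type, or \emph{$\Kum^n$-type}, contains the Albanese fibres of the analogous moduli spaces on abelian surfaces, with $v^2=2n+2$. Both have dimension $2n$, and we assume $n\geq 2$.

Let $\fM$ be an irreducible component of the moduli space of polarized varieties $(X,h)$ of one of these types. Moduli spaces of sheaves occur only along countably many proper subvarieties of $\fM$. The very general member has no description in terms of a surface, and few of its subvarieties are known.

\subsection{Lagrangian covering families}
A subvariety of a holomorphic symplectic variety is \emph{isotropic} if the symplectic form vanishes on its smooth locus. It is \emph{Lagrangian} if it also has half the ambient dimension. A \emph{Lagrangian covering family} is an algebraic family whose general member is a Lagrangian subvariety and whose members cover the ambient variety.

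\begin{conjecture}[O'Grady, see \cite{GLZ22,Voi22}]\label{conj}
Every projective hyperk\"ahler variety has a Lagrangian covering family.
\end{conjecture}

The conjecture is clear for Lagrangian fibrations, and for varieties with a surface decomposition in the sense of Voisin \cite{Voi18a}. Among locally complete families it has been checked for Fano varieties of lines, LLSvS eightfolds and double EPW sextics (see \cite{GLZ22}), and for double EPW cubes \cite{FGLZ25}.

Guo, Liu and Zhang \cite{GLZ22} proposed to construct Lagrangians in the Bridgeland moduli spaces $\cM_\sigma(a,b)$ of a cubic or Gushel--Mukai fourfold by pushing objects forward from hyperplane sections. This was carried out for very general fourfolds in \cite{FGLZ24,LLPZ24}. These Lagrangians depend on at most $5$ or $8$ parameters, so they cannot cover $\cM_\sigma(a,b)$ once its dimension is large.

We show that the size of a family of Lagrangians does not matter. Our starting point is the following operation.

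\begin{example}\label{ex}
Let $C_1,C_2$ be numerically equivalent smooth curves on a K3 or abelian surface, meeting transversally. Let $E_1,E_2$ be line bundles of the same degree on them. For $p\neq q$ in $C_1\cap C_2$, the sheaves
\[
E_1\oplus E_2\qquad\text{and}\qquad E_1(p-q)\oplus E_2(q-p)
\]
are joined by a rational curve in the singular moduli space of semistable sheaves.
\end{example}

This rational curve does not deform over $\fM$. We prove that suitable iterates of the correspondence in Example~\ref{ex} nevertheless do (Theorem~\ref{thm:persist}). The resulting algebraic symplectic correspondences spread out any given Lagrangians.

\subsection{Main results}

\begin{theorem}\label{thm:K3}
Let $\fM$ be of $\mathrm{K3}^{[n]}$-type. The following are equivalent.
\begin{enumerate}
\item Every member of $\fM$ has a Lagrangian covering family.
\item The very general member of $\fM$ contains a non-constant algebraic family of Lagrangian subvarieties.
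\end{enumerate}
\end{theorem}

For the Kummer type the Lagrangian is allowed to be rigid.

\begin{theorem}\label{thm:Kum}
Let $\fM$ be of $\Kum^n$-type. The following are equivalent.
\begin{enumerate}
\item Every member of $\fM$ has a Lagrangian covering family.
\item The very general member of $\fM$ contains a Lagrangian subvariety.
\end{enumerate}
\end{theorem}

Neither theorem places a condition on the singularities of the Lagrangians, on $n$, or on the polarization. The next result has no hypothesis.

\begin{theorem}\label{thm:uncond}
Let $X$ be any projective variety of $\Kum^n$-type, with symplectic form $\omega$.
\begin{enumerate}
\item The variety $X\times X$, with the form $\pr_1^*\omega-\pr_2^*\omega$, has a Lagrangian covering family.
\item If $n\geq4$, then $X$ is covered by isotropic subvarieties of dimension $\lceil n/2\rceil$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:K3} turns the construction of \cite{GLZ22} into a proof of O'Grady's conjecture in unbounded dimension.

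\begin{corollary}\label{cor}
Conjecture~\ref{conj} holds for
\begin{enumerate}
\item the moduli spaces $\cM_\sigma(a,b)$ of a very general cubic fourfold, for all coprime $a,b$, and all their polarized deformations;
\item all projective fourfolds of $\mathrm{K3}^{[2]}$-type.
\end{enumerate}
\end{corollary}

\begin{remark}
We do not prove Conjecture~\ref{conj} for every $\fM$. For the two infinite series, Theorems~\ref{thm:K3} and~\ref{thm:Kum} reduce it to finding the first Lagrangian, or the first moving one. That problem remains open in general.
\end{remark}

\begin{remark}
Several ingredients come from earlier work. Deforming reducible rational curves along a Hodge locus goes back to Bogomolov--Mumford and Mori--Mukai. We follow \cite{Ran95,BrL00,CMP24}; see \cite{LMP21} for singular symplectic varieties. The correspondences we obtain are K-correspondences in the sense of \cite{Voi04}. Pairs of transverse Lagrangian fibrations were used in \cite{KLV14}, and Betti maps of Lagrangian fibrations in \cite{Voi18b}.
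\end{remark}

\subsection{Notation and conventions}
\begin{itemize}
\item The ground field is $\CC$, and subvarieties are irreducible.
\item The Beauville--Bogomolov and Mukai pairings are both written $(\,,\,)$.
\item We put $N=2n-2$ for the $\mathrm{K3}^{[n]}$-type and $N=2n+2$ for the $\Kum^n$-type.
\item For a symplectic variety $Y$, we write $\overline Y$ for $Y$ with the opposite form.
\item A germ of a submanifold is \emph{algebraic} if it lies in an algebraic subvariety of the same dimension. A germ of a map is algebraic if its graph is.
\end{itemize}

\section{Moduli spaces with two Lagrangian fibrations}\label{sec:prelim}

This section chooses the point of $\fM$ at which all computations take place.

\subsection{Isotropic subvarieties}

\begin{lemma}\label{lem:spec}
Fix an integer $d\geq 2$.
\begin{enumerate}
\item Suppose every point of an $e$-dimensional germ of a submanifold of $X$ lies on an isotropic subvariety of dimension at least $d$. Then some algebraic family of $d$-dimensional isotropic subvarieties sweeps out a subvariety of dimension at least $e$.
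\item A family of isotropic subvarieties of the very general member of $\fM$ extends over a finite \'etale cover of a dense open subset of $\fM$. The classes of its members are annihilated by $h^\perp\subset H^2(X,\QQ)$.
\item If the very general member of $\fM$ is covered by $d$-dimensional isotropic subvarieties, then so is every member.
\end{enumerate}
Parts \textup{(1)} and \textup{(3)} also hold for $X\times\overline X$.
\end{lemma}

\begin{proof}
An effective $d$-cycle $W$ is isotropic if and only if $\int_W\omega\bar\omega h^{d-2}=0$. If $X$ has Picard rank one, then $h^\perp$ is an irreducible Hodge structure, so $W$ is isotropic if and only if $h^\perp\cup[W]=0$. This condition is topological, and it implies isotropy on every member of $\fM$. The relative Chow variety has countably many components, each proper over $\fM$. All three statements follow, using Baire's theorem. For $X\times\overline X$, use the classes $\pr_1^*\alpha-\pr_2^*\alpha$ with $\alpha\in h^\perp$.
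\end{proof}

\begin{lemma}\label{lem:lin}
Let $V_1,V_2$ be symplectic vector spaces. For subspaces $A\subset V_1\oplus V_2$ and $B\subset V_2$, put $A\circ B=\pr_1(A\cap(V_1\oplus B))$. Then
\[
(A\circ B)^\perp=A^\perp\circ B^\perp .
\]
If $A$ is Lagrangian and $B$ is isotropic of dimension $\frac12\dim V_2-e$, then $A\circ B$ is isotropic of dimension at least $\frac12\dim V_1-e$.
\end{lemma}

\begin{proof}
We have $A\circ B=(A+B)\cap V_1$, and its orthogonal in $V_1$ is $\pr_1((A+B)^\perp)$. This gives the formula. For the second claim, choose a Lagrangian $B'\supset B$. Then $A\circ B'$ is Lagrangian by the formula, and $A\circ B$ has codimension at most $e$ in it.
\end{proof}

\subsection{Special members}
In the K3 case, an ``Albanese fibre'' of a moduli space means the moduli space itself.

\begin{proposition}\label{prop:special}
Every dense open subset of $\fM$ contains a member $(X,h)$ with the following properties.
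\begin{enumerate}
\item The space $\NS(X)_\QQ$ has a basis of isotropic classes $f_\pm=kh\pm u$, with $k>0$ and $u\in h^\perp$.
\item There are twisted K3, respectively abelian, surfaces $(S_\pm,\alpha_\pm)$ with $\NS(S_\pm)=\ZZ H_\pm$ and $H_\pm^2=N$, and Mukai vectors $v_\pm=(0,H_\pm,*)$. There is a Fourier--Mukai equivalence between them which, for $j=1,2$, identifies the semistable sheaves of class $jv_+$ with those of class $jv_-$.
\item The variety $X$ is an Albanese fibre of the moduli space $\hX$ of class $v_\pm$. The two support maps $X\to|H_\pm|=\PP^n$ are the fibrations defined by $f_\pm$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $H^2(X,\ZZ)=v^\perp$ inside the Mukai lattice, with $v^2=N$ \cite{Mar11,Mar23}. By Eichler's criterion, $h^\perp$ contains a unimodular hyperbolic plane, with standard basis $e,e'$. Put
\[
u=e-\tfrac12k^2(h,h)e',\qquad f_\pm=kh\pm u .
\]
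Then $f_\pm$ is isotropic and $(f_\pm,e')=\pm1$. The loci where $u$ is algebraic give infinitely many distinct divisors of $\fM$ as $k$ varies, so almost all of them meet the given open set. Let $X$ be a very general point of one of these. Then $\NS(X)=\ZZ h\oplus\ZZ u$. The algebraic Mukai lattice is $\Lambda=\Lambda_0\oplus\ZZ u$, where $\Lambda_0$ is the saturation of $\ZZ v\oplus\ZZ h$. We impose two conditions on $k$.

First, the ternary form $\Lambda_0\oplus\langle2\rangle$ is anisotropic over $\RR$, hence also over some $\QQ_p$. We take $k$ divisible by $p^2$. Suppose $w+ju\in\Lambda$ has square $-2$, with $w\in\Lambda_0$. Then $w^2=-2+j^2k^2(h,h)$ is $-2$ times a square in $\QQ_p^*$, which is impossible. So $\Lambda$ has no spherical classes.

Second, every negative vector of $\NS(X)$ has square at most $-(2k-1)(h,h)$. We take $k$ so large that this number is less than $-4N^3$.

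Complete $f_+$ to a hyperbolic plane in the Mukai lattice. This identifies the Mukai lattice with that of a twisted surface $(S_+,\alpha_+)$, so that $f_+$ is the class of a point up to sign. By the Torelli theorem, $X$ is birational to an Albanese fibre of the moduli space of class $v$. For K3 surfaces see \cite{Mar11} and \cite[\S4]{Huy17}. For abelian surfaces, where one may have to pass to the dual surface, see \cite{Mar23,DMMN26}. We have $\NS(S_+)=(f_+^\perp\cap\Lambda)/\ZZ f_+$. The image of $v$ generates this group, because $v$ is primitive, $(v,e')=0$ and $(f_+,e')=1$.

Let $S_-$ be the moduli space of stable objects of class $f_-$. Its twisted universal family gives a Fourier--Mukai equivalence \cite{Yos06,BM14,MYY14}. The same argument describes $\NS(S_-)$.

There are no walls for $v$ or $2v$. Indeed, suppose that a semistable object of one of these classes has a stable factor of class $w\notin\QQ v$. The classes of all stable factors have non-negative square. They lie in one closed positive cone of a hyperbolic plane containing $v$. Hence $0\leq(w,v)\leq2N$, and $Nw-(w,v)v$ is a negative vector of $\NS(X)$ of square at least $-4N^3$. This was excluded.

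Since there are no spherical objects, the large volume limits of $S_+$ and $S_-$ lie in the same component of the stability manifold \cite{HMS08}. After a shift, this proves (2). Both $f_+$ and $f_-$ are now nef on the Albanese fibre, so it has no other hyperk\"ahler birational model. This proves (3).
\end{proof}

We fix such an $X$, and write $S,H,v$ for $S_+,H_+,v_+$. Let $\pi_\pm\colon\hX\to B_\pm$ be the support map to the variety of all curves of class $H_\pm$. All these curves are integral, and their linear systems are base point free. The fibres of $\pi_\pm$ are compactified Jacobians, hence integral.

Put $J=\Aut^0(\hX)$. In the K3 case it is trivial. In the Kummer case it is an abelian fourfold, acting by translations of $S_\pm$ and by tensoring with $\Pic^0(S_\pm)$. The map $J\times X\to\hX$ is then \'etale of degree $(n+1)^4$, as one sees by deforming to the untwisted case \cite{Yos06,DMMN26}.

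\begin{lemma}\label{lem:transverse}
The restriction of $\pi_\mp$ to the fibre of $\pi_\pm$ over a smooth curve is finite and surjective.
\end{lemma}

\begin{proof}
The determinant line bundle attached to $f_\mp$ is numerically a pull-back from $B_\mp$. On the Jacobian of a curve in $S_\pm$, it is numerically $(f_+,f_-)$ times the theta divisor, up to sign. As $(f_+,f_-)\neq0$, the restriction is finite. Its source and target have the same dimension.
\end{proof}

\subsection{The moduli space of class $2v$}
Put $Y=X\times X\times J$, and write $E_x$ for the sheaf corresponding to $x\in X$. Let $M$ be the Albanese fibre of the moduli space of class $2v$ which contains the image of the finite map
\begin{equation}\label{eq:Y}
Y\ni(x,x',g)\longmapsto gE_x\oplus g^{-1}E_{x'} .
\end{equation}
This image is a component of the singular locus of $M$. Let $\Sigma$ be its open subset where the two summands are not isomorphic. It has codimension $2N-2$ in $M$, and \eqref{eq:Y} is \'etale over it.

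\begin{proposition}\label{prop:M}
The variety $M$ is primitive symplectic. Let $(M_t)_{t\in\Delta}$ be its universal locally trivial deformation.
\begin{enumerate}
\item The map \eqref{eq:Y} deforms to maps $Y_t=X_t\times X_t\times J_t\to M_t$. The symplectic form induced on $Y_t$ is the same on the two factors $X_t$.
\item Restriction to the first factor is an isomorphism $H^2(M,\QQ)\to H^2(X,\QQ)$, and $(X_t)_{t\in\Delta}$ is the universal deformation of $X$.
\end{enumerate}
\end{proposition}

\begin{proof}
For twisted K3 surfaces the first assertion is in \cite{Sac23}. In the abelian case, $(S,H,\alpha_+)$ is very general in an irreducible family of polarized surfaces with constant B-field. This family has members with trivial Brauer class on which $H$ is $2v$-generic (cf.\ \cite[Appendix~A]{DMMN26}). For those members the assertion is proved in \cite{PR23}. Over a curve through such a member the relative moduli space is flat, because its special fibre is integral. Canonical singularities deform, and $h^1(\oh)$ and $h^2(\oh)$ of the Albanese fibres are upper semicontinuous. So the assertion holds for the very general member.

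By \cite{BL22}, the germ $\Delta$ is smooth and its period map is a local isomorphism. The normalization of the singular locus deforms locally trivially. Its quasi-\'etale cover $Y$ deforms with it, and so does the deck transformation $(x,x',g)\mapsto(x',x,g^{-1})$. Every small deformation of $Y$ is a product of deformations of the three factors. The deck transformation exchanges the first two factors and preserves the induced form. This proves (1).

The restriction map is non-zero, and it is a morphism of Hodge structures for every $t$. For very general $t$ its source is irreducible, so it is injective. At $t=0$ its image contains the transcendental part. It also contains $f_\pm$, because of the support maps $M\to|2H_\pm|$. So it is bijective, and (2) follows by comparing the period maps.
\end{proof}

Let $\Delta_h\subset\Delta$ be the smooth hypersurface on which $h$ stays algebraic. It is a chart of $\fM$ at $(X,h)$. The class $2kh=f_++f_-$ is ample on $M$, so $M_t$ and $Y_t$ are projective for $t\in\Delta_h$.

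\section{Deformations of symplectic correspondences}\label{sec:corr}

\subsection{Good pairs}
Call $y=(E_1,E_2)\in\hX\times\hX$ \emph{transverse} if the supports $C_1,C_2\subset S$ meet transversally, in $N$ points. In this case
\[
K_y:=\Ext^1(E_1,E_2)=\bigoplus_{p\in C_1\cap C_2}\CC e_p .
\]
Serre duality identifies the local classes in $\Ext^1(E_2,E_1)$ with the dual basis $e_p^*$ of $K_y^\vee$. For $p\neq q$ in $C_1\cap C_2$, put
\[
\tau_{pq}(y)=(E_1(p-q),E_2(q-p)).
\]
Letting $p,q$ vary with the curves, we regard $\tau_{pq}$ as a germ of a biholomorphism. It is a branch of a finite \'etale correspondence on the transverse locus, and its inverse is $\tau_{qp}$.

If the supports of $y$ in $S_-$ are transverse, we get in the same way a second basis $e'_{p'}$ of $K_y$, and germs $\tau'_{p'q'}$.

\begin{definition}
A pair $y$ is \emph{good} if it is transverse on both surfaces, and if $e_p^*(e'_{p'})\neq0$ and $e'^*_{p'}(e_p)\neq0$ for all $p$ and $p'$.
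\end{definition}

This condition is Zariski open and symmetric in $E_1,E_2$.

\begin{lemma}\label{lem:good}
For every $E_1\in\hX$, the pair $(E_1,E_2)$ is good for general $E_2\in\hX$.
\end{lemma}

\begin{proof}
It is enough to find such an $E_2$ in $X$. Transversality holds for general $E_2$ by Bertini's theorem. Let $C^\pm$ be the normalization of the support of $E_1$ in $S_\pm$, and let $I_\pm\subset C^\pm\times|H_\pm|$ be the incidence variety. It is a projective bundle over $C^\pm$, generically finite over $|H_\pm|$.

The variety $X'=I_+\times_{|H_+|}X$ is flat over $I_+$. Its fibres are reduced and Cohen--Macaulay, and the general one is smooth. Hence $X'$ is normal, and so is the general fibre of $X'\to|H_-|$. This fibre is the preimage of the diagonal under a surjection $I_+\times A\to\PP^n\times\PP^n$, where $A$ is a general fibre of $X\to|H_-|$. It is connected by \cite{FH79}, and therefore irreducible.

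It follows that $X'\times_{|H_-|}I_-$, which parametrizes the triples $(p,E_2,p')$, has only one component dominating $X$. Neither $e_p^*(e'_{p'})$ nor $e'^*_{p'}(e_p)$ vanishes identically on that component, since they are the entries of invertible matrices.
\end{proof}

\subsection{Lines of extensions}
Near a point $y\in\Sigma$, the variety $M$ is the product of $\Sigma$ with the cone of traceless $N\times N$ matrices of rank at most one (cf.\ \cite[\S1.4]{OG99}). It has a local symplectic resolution $M'$. The exceptional locus $\cZ\to\Sigma$ is a $\PP^{N-1}$-bundle, and its fibre $P=\PP(K_y)$ parametrizes the non-split extensions of $E_1$ by $E_2$. Locally, $M'$ is the space of simple sheaves with Mukai's form, intersected with the Albanese fibre.

We use a standard fact about any locus $\cZ$ of non-split extensions between two simple sheaves with no morphisms in either direction. If $P$ is one of its fibres, then $T\cZ=(TP)^\perp$. So on a line $\ell\subset P$ we have
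\begin{equation}\label{eq:normal}
(TM'/T\cZ)|_\ell=\Omega_P|_\ell\ \text{ has no sections},\qquad (T\cZ/TP)|_\ell\ \text{ is trivial}.
\end{equation}

\begin{lemma}\label{lem:line}
Let $y$ be transverse and put $y'=\tau_{pq}(y)$. Resolve $M$ as above near $y$ and $y'$. Then there is a second locus of extensions $\cZ'$, with a fibre $P'\cong\PP^{N-1}$, and a line $\ell\subset P'$ contained in $M'$, such that:
\begin{enumerate}
\item $\ell$ starts at $[e_q]\in\PP(K_y)$ and ends at $[e_p]\in\PP(K_{y'})$, and its other points are stable sheaves;
\item at both ends, the symplectic form pairs $TP$ and $TP'$ perfectly;
\item under these pairings, $T\ell$ is spanned by $e_p^*$ at the start and by $e_q^*$ at the end.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $A=E_1(-q)$, $B=E_2(q)$ and $P'=\PP\Ext^1(B,A)$. Let $\ell$ be the line spanned by the local classes at $p$ and $q$.

If both local components of an extension $G$ are non-zero, its maximal subsheaves supported on $C_1$ and $C_2$ are $E_1(-q)$ and $E_2(-p)$. So $G$ is stable. If only the component at $q$ is non-zero, then $G$ contains $B(-q)=E_2$ with quotient $A(q)=E_1$. It is the extension $[e_q]\in\PP(K_y)$. Since $y'=(A(p),B(-p))$, the other end is obtained by exchanging $p$ and $q$.

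At the start, the composites $A\to G\to E_1$ and $E_2\to G\to B$ are the natural inclusions. So Mukai's form between $TP$ and $TP'$ is given by the induced map $\Ext^1(B,A)\to\Ext^1(E_2,E_1)=K_y^\vee$. This map is an isomorphism on the local summands at all points other than $q$. That proves (2) and (3).
\end{proof}

In particular $\tau_{pq}$ preserves Albanese fibres, so it lifts to a germ on $Y$. The same holds for $\tau'_{p'q'}$.

Let $\beta_\pm\in H_2(M,\QQ)$ be the classes of these lines for the two surfaces. By Proposition~\ref{prop:M} we may regard them as elements of $\NS(X)_\QQ$. The class $\beta_\pm$ has positive degree. It is orthogonal to $f_\pm$, since the support is constant along the line. Hence $\beta_\pm\in\QQ_{>0}f_\pm$. We can therefore fix an integer $a>0$ such that, for every positive multiple $k$ of $a$ and for either sign,
\begin{equation}\label{eq:class}
k\beta_\pm+l\beta_\mp\in\QQ h\quad\text{for some integer }l>0 .
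\end{equation}
From now on the letter $k$ denotes such a multiple.

\subsection{Chains of lines}

\begin{definition}
A germ of a biholomorphism $\Phi$ of $Y$ is \emph{persistent} if it extends to a holomorphic family $(\Phi_t)_{t\in\Delta_h}$ of algebraic symplectic germs on $Y_t$.
\end{definition}

Persistent germs are closed under composition and inversion. They include the translations by $J$.

\begin{theorem}\label{thm:persist}
Let $k$ be a positive multiple of $a$, and let $\tau$ be one of the germs $\tau_{pq}$ or $\tau'_{p'q'}$ at $y$. If $\tau^k(y)$ is good, then $\tau^{2k}$ is persistent at $y$.
\end{theorem}

\begin{proof}
By symmetry, take $\tau=\tau_{pq}$. Choose any $\tau'=\tau'_{p'q'}$ at $\tau^k(y)$, and choose $l$ as in \eqref{eq:class}. We will show that $\tau'^l\tau^k$ is persistent at $y$. The same statement for $\tau_{qp}$ says that $\tau'^l\tau^{-k}$ is persistent at $\tau^{2k}(y)$. The theorem then follows from
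\[
\tau^{2k}=(\tau'^l\tau^{-k})^{-1}\circ(\tau'^l\tau^k).
\]

\textbf{Step 1: the chain.}
Let $y=y_0,y_1,\dots,y_{k+l}$ be obtained by applying $\tau$ exactly $k$ times and then $\tau'$ exactly $l$ times. Resolve $M$ near each $y_j$ and call the result $M'$. If two of the $y_j$ have the same image in $M$, we use separate copies of its neighbourhood; only the germ of $M'$ along an immersed curve will matter. By local triviality, $M'$ and $\cZ\to\Sigma$ extend to smooth families over $\Delta$.

Lemma~\ref{lem:line} gives a line $\ell_j$ from $\PP(K_{y_{j-1}})$ to $\PP(K_{y_j})$. For $0<j<k+l$, suppose that $\ell_j$ ends at $[e]$ with direction $\phi$, and that $\ell_{j+1}$ starts at $[\tilde e]$ with direction $\tilde\phi$. Then
\begin{equation}\label{eq:nondeg}
\phi(\tilde e)\neq0\qquad\text{and}\qquad\tilde\phi(e)\neq0 .
\end{equation}
Indeed, for $j<k$ these numbers are $e_q^*(e_q)$ and $e_p^*(e_p)$, and similarly for $j>k$. For $j=k$ they are $e_q^*(e'_{q'})$ and $e'^*_{p'}(e_p)$, which are non-zero because $y_k$ is good.

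As $\phi(e)=0$, the points $[e]$ and $[\tilde e]$ are distinct. Let $m_j\subset\PP(K_{y_j})$ be the line through them. We obtain a stable map of genus zero
\[
R=\ell_1\cup m_1\cup\ell_2\cup\dots\cup\ell_{k+l}\longrightarrow M',
\]
with two marked points, at the start of $\ell_1$ and at the end of $\ell_{k+l}$. By \eqref{eq:nondeg}, the symplectic form $\omega$ pairs the two branches non-trivially at every node.

Let $\mathcal D$ be the germ of the space of deformations of this pointed map into the fibres $M'_t$, $t\in\Delta$, for which both marked points stay on $\cZ_t$. Let $\Sigma_\Delta$ be the total space of the family $\Sigma_t$. The marked points give two maps $s,s'\colon\mathcal D\to\Sigma_\Delta$.

\textbf{Step 2: $s$ is unramified.}
Consider a tangent vector in the kernel of $ds$. It is a first order deformation inside $M'$.

Write a deformed node as $zw=c\varepsilon$. On the branch $w=0$, the deformation defines a normal vector field $\nu$ with polar part $(c/z)\partial_w$. So on each component of $R$ we get a meromorphic $1$-form $\omega(\nu,\partial_z)\,dz$. Its only poles are at the nodes, with residues $c\,\omega(\partial_w,\partial_z)$. The component $\ell_1$ has a single node, so $c=0$ there by the residue theorem. Continuing along the chain, we find that no node is smoothed.

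The deformation is therefore given by a section $\nu$ of $TM'|_R$. By \eqref{eq:normal}, it is tangent to the locus $\cZ'$ along each $\ell_j$, and to $\cZ$ along each $m_j$. Again by \eqref{eq:normal}, if it is tangent to the fibre $P'$ or $P$ at one point of a component, then it is so along the whole component. At every node and marked point, Lemma~\ref{lem:line}(2) gives
\[
TP\cap T\cZ'=0,\qquad TP'\cap T\cZ=0 .
\]
At the first marked point $\nu$ lies in $TP\cap T\cZ'$, so it vanishes there. Hence $\nu$ is tangent to $P'$ along $\ell_1$. At the next node it lies in $TP'\cap T\cZ$, so it vanishes again. By induction, $\nu$ moves each line inside its projective space and fixes two of its points. Thus the deformation is trivial.

\textbf{Step 3: the image of $s$.}
The canonical bundle of $M'$ is trivial, and each incidence condition is given by $N-1$ equations. The usual dimension estimate for stable maps gives
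\[
\dim\mathcal D\geq\dim\Delta+(\dim M-3)+2-2(N-1)=\dim\Delta_h+\dim\Sigma .
\]
The lines $m_j$ are contracted in $M$, so the class of $R$ in $M$ is $k\beta_++l\beta_-\in\QQ h$. Hence the image of $s$ lies in $\Sigma_{\Delta_h}$. By Step 2, $s$ is a closed embedding of germs. So it is an isomorphism from $\mathcal D_{\mathrm{red}}$ onto the germ of $\Sigma_{\Delta_h}$.

The map $s'\circ s^{-1}$ lifts to a holomorphic family of germs $\Phi_t$ on $Y_t$. We have $\Phi_0=\tau'^l\tau^k$, since Step 1 applies to all points near $y$.

\textbf{Step 4: $\Phi_t$ is algebraic and symplectic.}
Take a projective resolution of $M_t$ which is the blow-up of $\Sigma_t$ near $\Sigma_t$, and an isomorphism over the smooth locus. Its exceptional divisor over $\Sigma_t$ is a bundle of flag varieties. The holomorphic $2$-form restricts on this divisor to the pull-back of the symplectic form of $\Sigma_t$.

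Each deformed chain lifts to a connected union of rational curves in the resolution. So the points above $z$ and above $\Phi_t(z)$ are rationally equivalent. By Mumford's theorem \cite{Mum68}, the pairs with this property lie in a countable union of isotropic subvarieties of $Y_t\times\overline Y_t$. The graph of $\Phi_t$ lies in one of them. It has half the ambient dimension, so it is algebraic and Lagrangian.
\end{proof}

\section{Proof of Theorem~\ref{thm:K3}}

Only (2)$\Rightarrow$(1) needs a proof. On the very general member of $\fM$, choose a family of Lagrangians which sweeps out a subvariety of the least possible codimension $c$. By hypothesis $c<n$. We assume $c>0$ and derive a contradiction; Lemma~\ref{lem:spec}(3) then finishes the proof.

Cut the family down to dimension $n-c$ and spread it out by Lemma~\ref{lem:spec}(2). Over a dense open subset of $\fM$, its general member stays irreducible and its evaluation map stays generically finite. Choose $X$ in this open subset as in Proposition~\ref{prop:special}. Let $Z\subset X$ be the swept subvariety, and write $\pi=\pi_+\colon X\to|H|$.

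Near a general point $x$, the variety $Z$ is smooth and foliated by algebraic Lagrangians, and this foliated germ deforms over $\Delta_h$. The class $[L]$ of a member satisfies $u\cup[L]=0$. So $f_+^n\cdot[L]$ is a positive multiple of $h^n\cdot[L]$, and the leaf $L_x$ through a general point $x$ is \'etale over $|H|$. We have $(T_xZ)^\perp\subset T_xL_x$. Put
\[
\Xi_x=d\pi\big((T_xZ)^\perp\big)\subset T_{\pi(x)}|H| .
\]
This subspace has dimension $c$.

\subsection{Betti coordinates}
Locally over the smooth curves, the relative Jacobian is a trivial bundle of real tori $\RR^{2n}/\ZZ^{2n}$. The coordinates of a section in this trivialization form its \emph{Betti map}, which is real analytic.

\begin{lemma}\label{lem:betti}
Consider $(p-q,q-p)\in\Jac(C)\times\Jac(C')$, where $p\neq q$ lie in $C\cap C'$.
\begin{enumerate}
\item For very general $(C,C')\in|H|^2$, its positive multiples are Zariski dense.
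\item Its Betti map, from an open subset of $|H|^2$ to $\RR^{4n}$, is a local diffeomorphism almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
By Picard--Lefschetz theory, the monodromy group of $|H|$ is Zariski dense in $\mathrm{Sp}_{2n}$. So the very general Jacobian is simple, and the period map is not constant. By \cite{Bak22} the period map is then generically finite. In particular $\Jac(C)$ and $\Jac(C')$ are not isogenous for very general $(C,C')$.

If one curve is fixed and the other moves, then $p$ moves. The difference map of a curve of genus $n\geq2$ has finite fibres off the diagonal. So $p-q$ is not torsion on either curve, and (1) follows.

For (2) we use Gao's criterion \cite[Theorem~1.1]{Gao20}. It concerns a section with Zariski dense multiples of an abelian scheme of relative dimension $g$. If its Betti map has generic rank less than $2g$, then there is a quotient of relative dimension $g'$ for which the image of the section in the universal abelian variety has dimension less than $g'$. In our case the non-zero quotients are, up to isogeny, the two factors and their product. They have $n$, $n$ and $2n$ moduli, so no such quotient exists.
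\end{proof}

Let $\gamma(C_1,C_2)\in\RR^{2n}$ be the Betti map of $q-p\in\Jac(C_2)$, for $p\neq q$ in $C_1\cap C_2$. Its partial derivative $\partial_1\gamma$ is the $\CC$-linear derivative of $q-p$ in the fixed Jacobian of $C_2$.

\begin{lemma}\label{lem:span}
Fix a general $C_2\in|H|$. Let $x_1$ run over the very general points of $Z$, put $C_1=\pi(x_1)$, and let $(p,q)$ run over all pairs in $C_1\cap C_2$. Then the spaces $\partial_1\gamma(\Xi_{x_1})$ span $\RR^{2n}$.
\end{lemma}

\begin{proof}
Otherwise they are all annihilated by a non-zero $\eta\in H^0(C_2,K_{C_2})$. Take $0\neq\xi\in\Xi_{x_1}$, and let $\dot p\in T_pC_2$ be the velocity of $p$ when $C_1$ moves in the direction $\xi$. Then $\eta(\dot p)$ is independent of $p\in C_1\cap C_2$. The sum of these numbers is zero by Abel's theorem, so each is zero.

A general $C_1$ avoids the zeros of $\eta$. Hence $\dot p=0$ for all $p$. This means that $\xi$ is tangent to the pencil spanned by $C_1$ and $C_2$. If the lemma failed for two curves $C_2$, then a general $C_1$ would lie on the line joining them. This is impossible because $n\geq2$.
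\end{proof}

\subsection{Composing with the correspondences}
By Lemmas~\ref{lem:good} and~\ref{lem:betti}, we can choose $x_2,x_3\in Z$, over very general curves $C_2,C_3$, and two points of $C_2\cap C_3$, such that:
\begin{itemize}
\item the Betti map $\beta$ of Lemma~\ref{lem:betti} is a local diffeomorphism at $(C_2,C_3)$;
\item $(E,x_3)$ is good for general $E$ over $C_2$, and $(x_2,E)$ is good for general $E$ over $C_3$.
\end{itemize}
Put $Q=d\beta(\Xi_{x_2}\oplus\Xi_{x_3})\subset\RR^{2n}\oplus\RR^{2n}$. It has real dimension $4c<4n$.

\begin{lemma}\label{lem:Q}
For very general $x_1\in Z$ and any $p\neq q$ in $C_1\cap C_2$, we have $\partial_1\gamma(\Xi_{x_1})\oplus0\subset Q$.
\end{lemma}

\begin{proof}
On $X^3$, let $\tau_{12}$ and $\tau_{23}$ be the germs acting on the indicated factors, for the chosen intersection points. By Lemma~\ref{lem:betti}(1), there is a positive multiple $k$ of $a$ such that both $\tau_{12}^k(x_1,x_2)$ and $(x_2+k(q-p),x_3)$ are good. For a large multiple $m$ of $a$, put
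\[
\Phi=\tau_{23}^{2m}\circ\tau_{12}^{2k}.
\]

Use the leaf $L_i=L_{x_i}$ as the zero section of $\pi$ near $C_i$. This gives coordinates $(b_i,\theta_i)\in|H|\times\RR^{2n}/\ZZ^{2n}$ on the $i$-th factor, with $L_i=\{\theta_i=0\}$. The map $\Phi$ preserves the $b_i$ and adds $2G$ to $(\theta_2,\theta_3)$, where
\[
G(b_1,b_2,b_3)=k\,(\gamma(b_1,b_2),0)+m\,\beta(b_2,b_3).
\]
As $m\to\infty$, the map $\frac1mG(C_1,\cdot,\cdot)$ converges in the $C^1$ topology to the local diffeomorphism $\beta$. So there are points $(b_2,b_3)$, tending to $(C_2,C_3)$, at which $G(C_1,b_2,b_3)\in\ZZ^{4n}$ and the derivative of $G$ in $(b_2,b_3)$ is invertible. Let $z\in L_1\times L_2\times L_3$ be the point over $(C_1,b_2,b_3)$.

The germ $\Phi$ at $z$ extends to algebraic symplectic germs $\Phi_t$ of $X_t^3$. Indeed, the two pairs at which Theorem~\ref{thm:persist} requires goodness converge to the two good pairs chosen above. For the second pair this uses $G\in\ZZ^{4n}$.

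By construction, $\Phi(L_1\times L_2\times L_3)$ meets $X\times L_2\times L_3$ transversally at $\Phi(z)$. The same then holds for all nearby leaves and all small $t$. By Lemma~\ref{lem:lin}, each such intersection projects onto an algebraic Lagrangian germ in the first factor. So the image in $X_t$ of the manifold germ
\[
\Phi_t(Z_t\times Z_t\times Z_t)\cap(X_t\times Z_t\times Z_t)
\]
is a union of algebraic Lagrangian germs. By Lemma~\ref{lem:spec}(1) and the minimality of $c$, the projection of this manifold to $X_t$ has rank at most $2n-c$ for very general $t$. Hence the same bound holds at $t=0$.

The image of the differential at $t=0$ is $d\Phi(TZ^3)\circ TZ^2$. By Lemma~\ref{lem:lin}, its orthogonal is $d\Phi((TZ^3)^\perp)\circ(TZ^2)^\perp$, which therefore has dimension at least $c$. All the spaces $(TZ)^\perp$ lie in $\{d\theta=0\}$. So the solutions $(\xi_1,\xi_2,\xi_3)\in\Xi_{z_1}\oplus\Xi_{z_2}\oplus\Xi_{z_3}$ of
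\[
k\,(\partial_1\gamma\,\xi_1+\partial_2\gamma\,\xi_2,\,0)+m\,d\beta(\xi_2,\xi_3)=0
\]
form a space of real dimension at least $2c$. In this equation $\xi_1$ determines $(\xi_2,\xi_3)$. Hence every $\xi_1\in\Xi_{z_1}=\Xi_{x_1}$ occurs in a solution.

Fix $\xi_1$ and let $m\to\infty$. Then $m(\xi_2,\xi_3)$ converges to an element of $\Xi_{x_2}\oplus\Xi_{x_3}$, and the equation gives $(\partial_1\gamma\,\xi_1,0)\in Q$.
\end{proof}

Lemmas~\ref{lem:span} and~\ref{lem:Q} give $\RR^{2n}\oplus0\subset Q$. Exchanging the roles of $x_2$ and $x_3$ gives $0\oplus\RR^{2n}\subset Q$. This contradicts $\dim_\RR Q<4n$, and Theorem~\ref{thm:K3} is proved. \qed

\section{Proof of Theorems~\ref{thm:Kum} and~\ref{thm:uncond}}

In this section $\fM$ is of $\Kum^n$-type and $X$ is as in Proposition~\ref{prop:special}. The translations by $J$ take over the role of the moving Lagrangian.

\subsection{Conjugating the translations}
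Call a germ on $\hX\times\hX$ \emph{admissible} if it is a composition of translations by $J\times J$ and of germs $\tau^{2k}$ as in Theorem~\ref{thm:persist}. Let $D_y\subset T_y(\hX\times\hX)$ be spanned by the vectors $(\Phi^*\xi)(y)$, with $\Phi$ admissible at $y$ and $\xi\in\Lie(J\times J)$. Let $U$ be the largest Zariski open set on which $D_y$ is the whole tangent space. Admissible germs are branches of \'etale algebraic correspondences, so $y\in U$ whenever $\Phi(y)\in U$.

\begin{lemma}\label{lem:U}
The set $U$ is not empty.
\end{lemma}

\begin{proof}
Let $y$ be general, with supports $C_1,C_2\subset S$. These curves are smooth and not linearly equivalent, and all germs $\tau_{pq}^{2a}$ are admissible at $y$. Let $V_\pm$ be the tangent space at $y$ to the fibre of $\pi_\pm\times\pi_\pm$. By Lemma~\ref{lem:transverse}, $V_+\oplus V_-$ is the whole tangent space. By symmetry it is enough to show that $V_+\subset D_y$.

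Let $(\eta_1,\eta_2)\in H^0(K_{C_1})\oplus H^0(K_{C_2})=V_+^\vee$ annihilate $D_y\cap V_+$. Take an element of $0\oplus\Lie J$ which translates $C_2$ by a vector $\xi\in\Lie S$. Its pull-back by $\tau_{pq}^{2a}$ differs from it by $2a$ times the derivative of $(p-q,q-p)$, up to sign. So this derivative lies in $D_y\cap V_+$.

Write $\xi=\xi_1+\xi_2$ with $\xi_i\in T_pC_i$. The point $p$ moves on $C_1$ with velocity $\xi_1$, and on $C_2$ with velocity $-\xi_2$. Define $\lambda_p\in(\Lie S)^\vee$ by $\lambda_p(\xi)=\eta_1(\xi_1)+\eta_2(\xi_2)$. The derivative above pairs with $(\eta_1,\eta_2)$ to give $\lambda_p(\xi)-\lambda_q(\xi)$. Hence all the $\lambda_p$ are equal to a single $1$-form $\lambda$ on $S$.

It follows that $\eta_i-\lambda|_{C_i}$ vanishes on $C_1\cap C_2$. But $K_{C_1}(-C_1\cap C_2)=\oh_S(C_1-C_2)|_{C_1}$ is a non-trivial line bundle of degree zero, and likewise on $C_2$. So $\eta_i=\lambda|_{C_i}$ for $i=1,2$.

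Finally, $D_y\cap V_+$ contains $\Lie\Pic^0(S)$ acting on the first factor. Therefore $\int_{C_1}\lambda\wedge\bar\lambda=0$, and $\lambda=0$.
\end{proof}

\begin{lemma}\label{lem:U2}
If $E_1\in\hX$ has smooth support in $S$, then $U$ meets $\{E_1\}\times\hX$.
\end{lemma}

\begin{proof}
Let $U_1$ be the first projection of $U$. Let $A_1$ be a fibre of $\pi_+$ or $\pi_-$ over a smooth curve $C_1$. We claim that if $U_1$ meets $A_1$, then it contains $A_1$.

Any two points of $C_1$ lie on further curves of the same class. A dimension count then shows that, for very general $C_2$, some pair $p,q\in C_1\cap C_2$ is very general in $C_1\times C_1$. The positive multiples of $a(p-q)$ are then Zariski dense in $\Jac(C_1)$.

Let $A_2$ be the fibre over $C_2$. Both $U$ and the set of good pairs meet $A_1\times A_2$, the latter by Lemma~\ref{lem:good}. Given $E_1\in A_1$, we can therefore find a multiple $k$ of $a$ such that, for general $E_2\in A_2$, the pair $\tau^k(E_1,E_2)$ is good and $\tau^{2k}(E_1,E_2)$ lies in $U$. Then $(E_1,E_2)\in U$, which proves the claim.

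By Lemma~\ref{lem:U} and the claim, $U_1$ contains a general fibre of $\pi_-$. This fibre meets every fibre of $\pi_+$, by Lemma~\ref{lem:transverse}. We conclude by applying the claim once more.
\end{proof}

\begin{proposition}\label{prop:spread}
Let $x_0\in X$ be a sheaf with smooth support in $S$. For all small $t\in\Delta_h$ the following hold.
\begin{enumerate}
\item The variety $X_t\times\overline X_t$ has a Lagrangian covering family.
\item If $W\subset X_t$ is an isotropic subvariety passing close enough to $x_0$, then $X_t$ is covered by isotropic subvarieties of dimension $\dim W$.
\end{enumerate}
\end{proposition}

\begin{proof}
The map $J\times Y\to\hX\times\hX$ given by $(j,x,x',g)\mapsto(jgE_x,jg^{-1}E_{x'})$ is \'etale and surjective. An admissible germ lifts to the product of a translation of $J$ and a persistent germ of $Y$.

By Lemma~\ref{lem:U2}, there are a point of $\{x_0\}\times X\times J$ and persistent germs $\Phi_1,\dots,\Phi_r$ at it such that the spaces $\Phi_i^*\Lie J$ span its tangent space in $Y$. This remains true at all nearby points $y\in Y_t$. For small $g=(g_1,\dots,g_r)\in J_t^r$, the germ
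\[
\Psi_g=(\Phi_{1,t}^{-1}\,g_1\,\Phi_{1,t})\circ\dots\circ(\Phi_{r,t}^{-1}\,g_r\,\Phi_{r,t})
\]
is algebraic and symplectic. The map $g\mapsto\Psi_g(y)$ is a submersion at the identity. Restrict $g$ to a slice on which it is a local isomorphism. Then the graphs $\Gamma_g$ of the $\Psi_g$ foliate a neighbourhood of $(y,y)$ in $Y_t\times\overline Y_t$ by algebraic Lagrangians.

Let $\delta$ be the diagonal of $(X_t\times J_t)\times\overline{X_t\times J_t}$, formed from the last two factors of $Y_t$. We regroup the factors as $Y_t\times\overline Y_t=Y'\times Y''$ and choose an isotropic subvariety $I\subset Y''$:
\begin{itemize}
\item for (1), take $Y'=X_t\times\overline X_t$ and $I=\delta$;
\item for (2), take $Y'=\overline X_t$ and $I=W\times\delta$, and choose the first coordinate of $y$ to be a smooth point of $W$.
\end{itemize}
In both cases $(y,y)\in Y'\times I$.

Consider a general point of $Y'\times I$ near $(y,y)$. By the constant rank theorem, the intersection of $Y'\times I$ with the leaf $\Gamma_g$ through this point is a manifold. It projects onto a germ in $Y'$ with tangent space $T\Gamma_g\circ TI$. This germ is algebraic and isotropic. By Lemma~\ref{lem:lin} it is Lagrangian in case (1), and of dimension at least $\dim W$ in case (2). Such germs pass through every point of an open subset of $Y'$, so Lemma~\ref{lem:spec}(1) applies.
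\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Kum} and of Theorem~\ref{thm:uncond}(1)]
The germ $\Delta_h$ contains very general points of $\fM$. So Theorem~\ref{thm:uncond}(1) follows from Proposition~\ref{prop:spread}(1) and Lemma~\ref{lem:spec}(3).

Suppose that the very general member of $\fM$ contains a Lagrangian. Spread it out to a flat family $L_t$ by Lemma~\ref{lem:spec}(2), and choose $X$ in the open set where this family is defined. Since $u\cup[L_0]=0$, we have $f_+^n\cdot[L_0]>0$. So $L_0$ dominates $|H|$ and contains a sheaf with smooth support. Now apply Proposition~\ref{prop:spread}(2) with $W=L_t$, and then Lemma~\ref{lem:spec}(3).
\end{proof}

\subsection{The fixed locus of an involution}
Let $\Aut_0$ denote the group of automorphisms acting trivially on $H^2$. It is a deformation invariant, isomorphic to $(\ZZ/(n+1))^4\rtimes\ZZ/2$ \cite{BNS11,HT13}. Put $m=\lceil n/2\rceil$. On a generalized Kummer variety, the fixed locus of $-1$ has a component of $\mathrm{K3}^{[m]}$-type \cite{KMO22}, \cite[\S4]{Flo25}. By deformation we obtain an involution $\iota$ of the family $(X_t)$, and a smooth family of fixed components $F_t\subset X_t$ of $\mathrm{K3}^{[m]}$-type.

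\begin{lemma}\label{lem:F}
If $n\geq4$, then $F_0$ contains a sheaf with smooth support in $S$.
\end{lemma}

\begin{proof}
The polarization $H$ has type $(1,n+1)$, and $S$ contains no elliptic curve. So $H$ is very ample \cite[\S10.4]{BiL04}.

Consider the group generated by $J$ and by pull-back under $-1$, acting on $\hX$. The stabilizer of $X$ in it has order $2(n+1)^4$. It acts faithfully on $X$ and trivially on $H^2(X)=v^\perp$, so it equals $\Aut_0(X)$. The involution $\iota$ lies in no abelian subgroup of index two, hence not in $J$. Thus, for a suitable origin of $S$, it acts on supports by $-1$.

The fixed locus of $-1$ on $|H|$ consists of two linear spaces, each of dimension at most $m$ \cite[\S4.6]{BiL04}. On the other hand, $F_0$ is symplectic of dimension $2m$ and the fibres of $\pi_+$ are isotropic. So $\dim\pi_+(F_0)\geq m$, and $\pi_+(F_0)$ is one of the two linear spaces.

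It remains to see that the general curve in this linear subsystem is smooth. By Bertini's theorem we need only look at a base point $p$. In the embedding by $H$, the point $p$ lies in an eigenspace, so it is fixed by $-1$. Trivialize $H$ near $p$ by a section from the other eigenspace. Then the sections of that eigenspace become even functions, and those of our subsystem become odd. As $H$ is very ample, some odd function has non-zero differential at $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uncond}(2)]
The transcendental part of $H^2(F_t,\QQ)$ is the image of that of $X_t$, so it has rank at most $6$. Hence $F_t$ has Picard rank at least $17$, and it carries a non-zero isotropic divisor class by Meyer's theorem. So it has a rational Lagrangian fibration \cite{Mar14,Mat17}. The closures of the fibres are $m$-dimensional isotropic subvarieties of $X_t$ which cover a dense subset of $F_t$. The result follows from Lemma~\ref{lem:F}, Proposition~\ref{prop:spread}(2) and Lemma~\ref{lem:spec}(3).
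\end{proof}

\section{Examples of Lagrangian covering families}

We prove Corollary~\ref{cor}. The Chow variety has countably many components. So by Theorem~\ref{thm:K3}, it is enough to find uncountably many Lagrangian subvarieties in the very general member of each family.

\subsection{Bridgeland moduli spaces of cubic fourfolds}
Let $V$ be a very general cubic fourfold and let $a,b$ be coprime. Then $\cM_\sigma(a,b)$ is a very general member of a locally complete polarized family of $\mathrm{K3}^{[n]}$-type, with $n=a^2-ab+b^2+1$ \cite[\S29]{BLMNPS21}.

Let $V'\subset V$ be a smooth hyperplane section. By \cite[Theorem~8.2]{LLPZ24} and \cite[Theorem~A.4]{FGLZ24}, the moduli space of class $(a,b)$ in the Kuznetsov component of $V'$ is birational to a Lagrangian subvariety of $\cM_\sigma(a,b)$.

The Albanese variety of this moduli space is the intermediate Jacobian of $V'$. For $n>5$ this holds because the Abel--Jacobi map is surjective with connected fibres, the general one being Fano \cite{LLPZ24}. In the remaining cases $n=2$ and $n=4$, the moduli space is the Fano surface or the resolved theta divisor (see \cite{GLZ22}). The hyperplane sections of $V$ have uncountably many intermediate Jacobians. So they give uncountably many Lagrangians, which proves (1).

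\subsection{Fourfolds of $\mathrm{K3}^{[2]}$-type}
Every projective fourfold of $\mathrm{K3}^{[2]}$-type contains a uniruled divisor \cite{CMP24}. This divisor is a union of uniruled surfaces, necessarily uncountably many. A resolution of such a surface has no holomorphic $2$-forms, so the surface is Lagrangian. This proves (2).

\begin{thebibliography}{BLMNPS21}

\bibitem[Bak22]{Bak22}
B.~Bakker. A short proof of a conjecture of Matsushita. arXiv:2209.00604.

\bibitem[BiL04]{BiL04}
C.~Birkenhake and H.~Lange. \emph{Complex abelian varieties}. Second edition, Springer, 2004.

\bibitem[BL22]{BL22}
B.~Bakker and C.~Lehn. The global moduli theory of symplectic varieties. \emph{J. Reine Angew. Math.} 790, 2022.

\bibitem[BLMNPS21]{BLMNPS21}
A.~Bayer, M.~Lahoz, E.~Macr\`i, H.~Nuer, A.~Perry, and P.~Stellari. Stability conditions in families. \emph{Publ. Math. IH\'ES} 133, 2021.

\bibitem[BM14]{BM14}
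A.~Bayer and E.~Macr\`i. Projectivity and birational geometry of Bridgeland moduli spaces. \emph{J. Amer. Math. Soc.} 27, 2014.

\bibitem[BNS11]{BNS11}
S.~Boissi\`ere, M.~Nieper-Wi{\ss}kirchen, and A.~Sarti. Higher dimensional Enriques varieties and automorphisms of generalized Kummer varieties. \emph{J. Math. Pures Appl.} 95, 2011.

\bibitem[BrL00]{BrL00}
J.~Bryan and N.~C.~Leung. The enumerative geometry of K3 surfaces and modular forms. \emph{J. Amer. Math. Soc.} 13, 2000.

\bibitem[CMP24]{CMP24}
F.~Charles, G.~Mongardi, and G.~Pacienza. Families of rational curves on holomorphic symplectic varieties and applications to $0$-cycles. \emph{Compos. Math.} 160, 2024.

\bibitem[DMMN26]{DMMN26}
Y.~Dutta, D.~Mattei, S.~Muller, and H.~Nuer. Finite order symplectic birational self-maps on Kummer-type manifolds. arXiv:2605.08062.

\bibitem[FGLZ24]{FGLZ24}
S.~Feyzbakhsh, H.~Guo, Z.~Liu, and S.~Zhang. Lagrangian families of Bridgeland moduli spaces from Gushel--Mukai fourfolds. arXiv:2404.11598.

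\bibitem[FGLZ25]{FGLZ25}
S.~Feyzbakhsh, H.~Guo, Z.~Liu, and S.~Zhang. Double EPW cubes from twisted cubics on Gushel--Mukai fourfolds. arXiv:2501.12964.

\bibitem[FH79]{FH79}
W.~Fulton and J.~Hansen. A connectedness theorem for projective varieties, with applications to intersections and singularities of mappings. \emph{Ann. of Math.} 110, 1979.

\bibitem[Flo25]{Flo25}
S.~Floccari. K3 surfaces associated with varieties of generalized Kummer type. arXiv:2501.02315.

\bibitem[Gao20]{Gao20}
Z.~Gao. Generic rank of Betti map and unlikely intersections. \emph{Compos. Math.} 156, 2020.

\bibitem[GLZ22]{GLZ22}
H.~Guo, Z.~Liu, and S.~Zhang. A moduli theoretic approach to Lagrangian subvarieties of hyperk\"ahler varieties: Examples. arXiv:2203.13091.

\bibitem[HMS08]{HMS08}
D.~Huybrechts, E.~Macr\`i, and P.~Stellari. Stability conditions for generic K3 categories. \emph{Compos. Math.} 144, 2008.

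\bibitem[HT13]{HT13}
B.~Hassett and Y.~Tschinkel. Hodge theory and Lagrangian planes on generalized Kummer fourfolds. \emph{Mosc. Math. J.} 13, 2013.

\bibitem[Huy17]{Huy17}
D.~Huybrechts. The K3 category of a cubic fourfold. \emph{Compos. Math.} 153, 2017.

\bibitem[KLV14]{KLV14}
L.~Kamenova, S.~Lu, and M.~Verbitsky. Kobayashi pseudometric on hyperk\"ahler manifolds. \emph{J. Lond. Math. Soc.} 90, 2014.

\bibitem[KMO22]{KMO22}
L.~Kamenova, G.~Mongardi, and A.~Oblomkov. Symplectic involutions of $K3^{[n]}$ type and Kummer $n$ type manifolds. \emph{Bull. Lond. Math. Soc.} 54, 2022.

\bibitem[LLPZ24]{LLPZ24}
C.~Li, Y.~Lin, L.~Pertusi, and X.~Zhao. Higher dimensional moduli spaces on Kuznetsov components of Fano threefolds. arXiv:2406.09124.

\bibitem[LMP21]{LMP21}
C.~Lehn, G.~Mongardi, and G.~Pacienza. Deformations of rational curves on primitive symplectic varieties and applications. arXiv:2103.16356.

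\bibitem[Mar11]{Mar11}
E.~Markman. A survey of Torelli and monodromy results for holomorphic-symplectic varieties. In \emph{Complex and differential geometry}, Springer, 2011.

\bibitem[Mar14]{Mar14}
E.~Markman. Lagrangian fibrations of holomorphic-symplectic varieties of $K3^{[n]}$-type. In \emph{Algebraic and complex geometry}, Springer, 2014.

\bibitem[Mar23]{Mar23}
E.~Markman. The monodromy of generalized Kummer varieties and algebraic cycles on their intermediate Jacobians. \emph{J. Eur. Math. Soc.} 25, 2023.

\bibitem[Mat17]{Mat17}
D.~Matsushita. On isotropic divisors on irreducible symplectic manifolds. \emph{Adv. Stud. Pure Math.} 74, 2017.

\bibitem[Mum68]{Mum68}
D.~Mumford. Rational equivalence of $0$-cycles on surfaces. \emph{J. Math. Kyoto Univ.} 9, 1968.

\bibitem[MYY14]{MYY14}
H.~Minamide, S.~Yanagida, and K.~Yoshioka. Some moduli spaces of Bridgeland's stability conditions. \emph{Int. Math. Res. Not.}, 2014.

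\bibitem[OG99]{OG99}
K.~G.~O'Grady. Desingularized moduli spaces of sheaves on a K3. \emph{J. Reine Angew. Math.} 512, 1999.

\bibitem[PR23]{PR23}
A.~Perego and A.~Rapagnetta. Irreducible symplectic varieties from moduli spaces of sheaves on K3 and Abelian surfaces. \emph{Algebr. Geom.} 10, 2023.

\bibitem[Ran95]{Ran95}
Z.~Ran. Hodge theory and deformations of maps. \emph{Compos. Math.} 97, 1995.

\bibitem[Sac23]{Sac23}
G.~Sacc\`a. Moduli spaces on Kuznetsov components are irreducible symplectic varieties. arXiv:2304.02609.

\bibitem[Voi04]{Voi04}
C.~Voisin. Intrinsic pseudo-volume forms and K-correspondences. In \emph{The Fano Conference}, Univ. Torino, 2004.

\bibitem[Voi18a]{Voi18a}
C.~Voisin. Triangle varieties and surface decomposition of hyper-K\"ahler manifolds. arXiv:1810.11848.

\bibitem[Voi18b]{Voi18b}
C.~Voisin. Torsion points of sections of Lagrangian torus fibrations and the Chow ring of hyper-K\"ahler manifolds. In \emph{Geometry of moduli}, Springer, 2018.

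\bibitem[Voi22]{Voi22}
C.~Voisin. On the Lefschetz standard conjecture for Lagrangian covered hyper-K\"ahler varieties. \emph{Adv. Math.} 396, 2022.

\bibitem[Yos06]{Yos06}
K.~Yoshioka. Moduli spaces of twisted sheaves on a projective variety. \emph{Adv. Stud. Pure Math.} 45, 2006.

\end{thebibliography}

\end{document}
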